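\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}

\title{Milnor fillable surgeries and characterizing slopes for torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that an integral surgery of slope at least $2g(K)$ on a knot $K\subset S^3$ is an L-space $Y$. The fibration of the knot complement induces contact structures on $Y$ and on $-Y$. We prove that if either of them is Milnor fillable, then $K$ is an iterated torus knot. For small Seifert fibered $Y$ this gives a sharp genus inequality in which no hyperbolic knot attains equality. As applications, we determine for every $g$ which integers $n\ge 2g$ are characterizing slopes for $T_{2g+1,2}$, we prove the conjecture that a finite $\frac pq$--surgery on a hyperbolic knot has $|p|\ge17$, and we settle the last case of the Goda--Teragaito conjecture.
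\end{abstract}

\section{Introduction}

We write $S^3_r(K)$ for the result of $r$--surgery on a knot $K\subset S^3$, and $\cong$ for orientation preserving homeomorphism. One calls $r$ a \emph{characterizing slope} for $K_0$ when $K_0$ is the only knot $K$ with $S^3_r(K)\cong S^3_r(K_0)$.

Every nontrivial slope is characterizing for the unknot \cite{KMOS}, the trefoil and the figure-eight knot \cite{OS}. For a positive torus knot $T$, Ni \cite{NiEx} showed that all slopes $r\ge 4g(T)+4$ are characterizing, improving on \cite{NZ1,McCoy}. Ni and Zhang \cite{NZ2} dealt with all L-space slopes of $T_{5,2}$. They also recorded the conjecture that a finite surgery on a hyperbolic knot has numerator at least $17$.

For smaller slopes, Floer homology often shows that $K$ has the knot Floer homology of $T$, but it does not prevent $K$ from being hyperbolic. In genus two this gap was closed by Farber, Reinoso and Wang \cite{FRW}. In higher genus the known arguments stop near the slope $4g$. Baker \cite{Baker} treats lens space surgeries of slope at least $4g-1$. Guo \cite{Guo} and Schmalian--Sivek \cite{SS} use the dynamics of the monodromy, which in \cite{SS} handles finite surgeries of slope greater than $4g-3$ for $g\le5$.

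We give a criterion that works down to the slope $2g$ and does not require a model knot. If $Y=S^3_n(K)$ is an L-space with $n>0$, then $K$ is fibered \cite{Gh,NiFib}. The core $K^*$ of the surgery is therefore the binding of a rational open book, both in $Y$ and in $-Y$. Let $\xi_+$ and $\xi_-$ be the contact structures on $Y$ and $-Y$ supported by these open books \cite{BEV}. A contact manifold is \emph{Milnor fillable} if it is the link of a normal complex surface singularity with its field of complex tangencies. Our main result is the following.

\begin{thm}\label{thm:main}
Let $K\subset S^3$ be a nontrivial knot, and let $n\ge 2g(K)$ be an integer such that $S^3_n(K)$ is an L-space. If $\xi_+$ or $\xi_-$ is Milnor fillable, then $K$ is an iterated torus knot.
\end{thm}

The closest earlier result is due to Cornwell \cite{Cornwell}. For lens space surgeries with a universally tight induced contact structure, he showed that $K^*$ is homologous to the dual of a torus knot.

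For Seifert fibered surgeries the hypothesis can be read off from the genus. Suppose that an L-space $Y$ is Seifert fibered over $S^2$ with at most three singular fibers. Then $Y$ or $-Y$ bounds a negative definite star-shaped or linear plumbing $P$ with all weights at most $-2$. Let $b=b_2(P)$. Let $k\in H^2(P)$ be the class with $k\cdot v=-2-v\cdot v$ for each vertex $v$, and let $k^2\in\Q$ be its square.

\begin{thm}\label{thm:seifert}
Let $K$ be a knot of genus $g\ge1$ and $n\ge 2g$ an integer such that $Y=S^3_n(K)$ is an L-space of this kind. Then
\begin{align*}
(n+2-2g)^2&\le n\,(9-b-k^2)&&\text{if }\partial P=-Y,\\
(n-2g)^2&\ge n\,(1+b+k^2)&&\text{if }\partial P=Y.
\end{align*}
If equality holds, then $K$ is an iterated torus knot. The positive torus knot $T_{u,w}$ attains equality in the first line when $n<uw$, and in the second when $n>uw$.
\end{thm}

In particular, a hyperbolic knot cannot share both its genus $g$ and an $n$--surgery, $2g\le n\ne uw$, with $T_{u,w}$. For two-strand torus knots no assumption on the genus is needed.

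\begin{thm}\label{thm:T2}
Let $g\ge1$. An integer $n\ge 2g$ is a characterizing slope for $T_{2g+1,2}$ if and only if $(g,n)\notin\{(4,15),(5,21)\}$.
\end{thm}

\begin{cor}\label{cor:finite}
Let $K\subset S^3$ be a hyperbolic knot of genus $g$.

(1) If a nontrivial $\frac pq$--surgery on $K$ has finite fundamental group, then $|p|\ge17$.

(2) If $S^3_n(K)$ is a lens space with $n>0$, then $2g+8\le n\le 4g-1$.
\end{cor}

\begin{proof}
(1) After taking a mirror image we may assume $p,q>0$. Then $q\le2$ by \cite{BZ}, and $q=2$ implies $p\ge17$ by \cite{LiNi}. Let $q=1$. A cyclic surgery has $p\ge18$ \cite{Guo,SS}, and a prism manifold surgery has $p\ge28$ \cite{NZfin}.

For the other finite groups, Gu \cite{Gu} gives a list of knots, one of which has the same knot Floer homology and the same $p$--surgery as $K$. For $p\le16$ the entries are surgeries on the trefoil, the slopes $7,13$ on $T_{5,2}$, the slopes $10,14$ on $T_{4,3}$, and the slope $13$ on $T_{5,3}$. The trefoil is excluded by \cite{Gh}, and the rest by Theorem~\ref{thm:seifert}. (The last entry is the one not reached by earlier work.)

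(2) This is the conjecture of Goda and Teragaito \cite{GT}. By work of Baker, Greene, Guo and Schmalian--Sivek, surveyed in \cite[Section~1]{SS}, a counterexample would have $g=6$ and $S^3_{19}(K)\cong S^3_{19}(T_{5,4})$. Theorem~\ref{thm:seifert} rules this out.
\end{proof}

The $(-2,3,7)$--pretzel knot shows that the bound $17$ is sharp. Our method has definite limits. It says nothing about the knot when the inequalities of Theorem~\ref{thm:seifert} are strict, as they are for all hyperbolic Berge knots. So the Berge conjecture and the full classification of finite surgeries are not settled here. We also do not treat non-integral slopes or slopes below $2g$.

The proof of Theorem~\ref{thm:main} occupies the next section. We cap off the resolution of the singularity with a version of Gay's symplectic handle \cite{Gay}, as is done for cuspidal curves in \cite{GS}. The resulting closed manifold contains a holomorphic sphere of very small area. The monodromy of an L-space knot has no fixed points \cite{NiFix,GhSp,BS}, and this forces the sphere to cross $Y$ along $K^*$. The part of the sphere below the crossing is a ribbon concordance from an algebraic knot in $Y$ up to $K^*$, to which an argument of Gordon \cite{GoRib} applies. Theorems~\ref{thm:seifert} and \ref{thm:T2} are proved in Section~\ref{sect:apps}.

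\section{Proof of Theorem \ref{thm:main}}\label{sect:main}

Throughout this section $Y=S^3_n(K)$ is an L-space and $n\ge2g$, where $g=g(K)\ge1$. Let $M$ be the exterior of $K$, with fiber $\Sigma$, meridian $\mu$ and longitude $\ell=\partial\Sigma$. The open book of $K$ supports the standard contact structure on $S^3$ \cite{HePos}. Fix a sign $\e=\pm1$, and let $X_n(K)$ be the trace of the surgery.

For $0\le i\le n$, label by $i$ the restriction to $Y$ of the Spin$^c$ structure on $X_n(K)$ whose first Chern class evaluates to $n-2i$ on a generator of $H_2$. By \cite{NiWu},
\begin{equation}\label{eq:d}
d(Y,i)=\frac{(n-2i)^2-n}{4n}-2V_{\min(i,n-i)},\qquad V_j-V_{j+1}\in\{0,1\}.
\end{equation}
For an L-space knot the $V_j$ are the torsion coefficients of $\Delta_K$, so $V_{g-1}=1$ and $V_g=0$.

Given an almost complex structure $J$, call a homology class \emph{effective} if it is a nonnegative integral combination of classes of irreducible $J$--holomorphic curves. We will use two further results.

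\medskip
\noindent{\bf Fact (i)} Let $(Z,\omega)$ be a closed symplectic $4$--manifold with $b_1=0$, $b^+=1$ and canonical class $\kappa$, and let $J$ be compatible with $\omega$. If $A\cdot A-\kappa\cdot A\ge0$, then $A$ or $\kappa-A$ is effective. This is Taubes's theorem \cite{Taubes} combined with the wall crossing formula \cite{LiLiu}.

\smallskip
\noindent{\bf Fact (ii)} A normal surface singularity whose link is an L-space is rational \cite{Nem2}. The exceptional divisor of its minimal resolution is then a tree of smooth rational curves with normal crossings. A regular neighborhood $P$ of this divisor is \emph{sharp} \cite{Nem1}: each Spin$^c$ structure $\mathfrak t$ on $\partial P$ has an extension with $c_1^2+b_2(P)=4d(\partial P,\mathfrak t)$.

\begin{prop}\label{prop:flow}
For any $c\in(0,1)$ there are a fibration $t\colon M\to\R/\Z$ and a $1$--form $\beta$ with $dt\wedge d\beta>0$ having the following properties.

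(1) The vector field $R$ with $\iota_Rd\beta=0$ and $dt(R)=1$ has no closed orbit of period $1$.

(2) A collar of $\partial M$ has coordinates $(y,\theta,t)$, with $0<y\le y_0$ and $\theta\in\R/\Z$, in which $\beta=y(d\theta-c\,dt)$. The $t$--circles are meridians and the $\theta$--circles are longitudes.
\end{prop}

\begin{proof}
Put the monodromy $\phi$ in Nielsen--Thurston form, and let $\Sigma_0$ be the piece containing $\partial\Sigma$. Satellite L-space knots have braided patterns \cite{BM}. Hence $K$ has winding number at least $2$ in every companion solid torus, and no component of $\Sigma\setminus\Sigma_0$ is invariant.

On $\Sigma_0$ the map $\phi$ has no interior fixed point, and its fractional Dehn twist coefficient $c_0$ at $\partial\Sigma$ lies in $(0,1)$. In the pseudo-Anosov case this is \cite[Theorem~2.1, Propositions~2.2 and 2.9, Lemma~2.8]{BS}, together with the fact that $\phi$ is right-veering. In the periodic case $K$ is a $(u,w)$--torus knot or a $(u,w)$--cable with $u,w\ge2$, by \cite[Proposition~2.3, Lemma~2.8]{BS}. Then $c_0=1/uw$, and each orbit in the interior of $\Sigma_0$ has period $u$, $w$ or $uw$.

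Collapse the boundary circles of $\Sigma_0$ to marked points. The map preserves an area form, and it is smooth except, in the pseudo-Anosov case, at the singular and marked points. Near such a point it is a rigid identification composed with the time-one map of a Hamiltonian that vanishes on the prongs. As in \cite{CC}, cut this Hamiltonian off near the point. This creates no fixed point near a point that is moved by $\phi$. At the point corresponding to $\partial\Sigma$, the Hamiltonian flow preserves each sector between adjacent prongs, while the rotation through $2\pi c_0$ takes each sector to a nonadjacent one. So no new fixed point appears there either.

Now remove small round disks about the marked points, and reattach $\Sigma\setminus\Sigma_0$ with an area preserving representative of the monodromy. Add a collar to $\partial\Sigma$ on which the rotation number passes from $c_0$ to $c$ within $(0,1)$. The result is an area preserving monodromy without fixed points.

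The area form defines a closed $2$--form on $M$, equal to $dy\wedge(d\theta-c\,dt)$ near $\partial M$. It is exact because $H^2(M)=0$. After translating $y$ and adding a closed form to a primitive $\beta$, we obtain (2). By Stokes' theorem $y_0$ is the area of $\Sigma$, so it is positive.
\end{proof}

\begin{prop}\label{prop:cap}
There is a compact symplectic manifold $(X,\omega)$ whose boundary is concave, with a contact form $\lambda$ defining $(\e Y,\xi_\e)$, such that the following hold.

(1) If $\e=-1$, then $X\cong X_n(K)$, and we put $L=0$. If $\e=1$, then $X\cong -X_n(K)\#\mathbb{CP}^2$, and the class $L$ of a line is represented by a symplectic sphere.

(2) For a generator $C$ of the second homology of the trace and an integer $\Lambda>n$,
\[
C\cdot C=-\e n,\qquad c_1(X)\cdot C=n+1-\e-2g,\qquad [\omega]=\mathrm{PD}(-\e C+\Lambda L).
\]

(3) The only closed Reeb orbit of $\lambda$ with action at most $1$ is the simply covered orbit $K^*$, and it is nondegenerate.
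\end{prop}

\begin{proof}
Choose an irrational $\tau\in(0.8,0.9)$, and apply Proposition~\ref{prop:flow} with $c=(1+\e\tau)/n$. Rescale $\beta$ so that $|\beta(R)|<0.01$ and $y_0$ is very small. Extend $M$ to $\widehat M=M\cup(T^2\times[y_0,\infty))$, using the same formula for $\beta$. On $\R\times\widehat M$, with first coordinate $s$, put
\[
\lambda=s\,dt+\beta,\qquad\omega=d\lambda .
\]
On the end set $x=s-cy$. Then $\lambda=x\,dt+y\,d\theta$, so $(x,y)$ is the moment map of the torus action. Consider the region
\[
0.75\le\e s\le0.95,\qquad x\ge-1,\qquad \e(nx+y)\ge0,
\]
where the last two conditions are imposed only on the end. Let $W$ be its symplectic cut, in which $\mu$ is collapsed over the edge $x=-1$ and $n\mu+\ell$ is collapsed over the edge $nx+y=0$. The inward normals $(1,0)$ and $\e(n,1)$ form a basis of $\Z^2$, so $W$ is smooth. The corner $(-1,n)$ lies at $s=\e\tau$ and is the only critical point of $s$. Thus $W$ is the $2$--handle cobordism between $\{s=0.75\e\}$, which is the surgered manifold, and $\{s=0.95\e\}=S^3$.

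The form $\lambda$ descends to $W$ near $\{s=0.75\e\}$. Its Liouville field has $s$--component $s+\beta(R)$, so it points into $W$. The Reeb field is a positive multiple of $\e R$, and the contact orientation is that of $\e Y$. In the homology of the filling solid torus, $\e(\mu+c\ell)=-\tau\mu$ and $\ell=-n\mu$. So the Reeb field is positively transverse to the pages and positively tangent to the binding $K^*$. Hence $\lambda$ defines $\xi_\e$.

The orbit $K^*$ lies over the point with $x=-0.75/\tau$, so its action is $0.75/\tau\in(\frac12,1)$. Since $c$ is irrational, $K^*$ is nondegenerate and there are no other closed orbits outside $M$. A closed orbit in $M$ has period at least $2$, and hence action at least $2(0.75-0.01)>1$. This proves (3).

Near $\{s=0.95\e\}$ use the primitive $\lambda+dt$. It gives a contact form adapted to the open book of $K$, and so it is induced on the boundary of a star-shaped domain in $\mathbb C^2$. This end of $W$ is concave if $\e=-1$ and convex if $\e=1$. In the first case glue in the domain. In the second, glue in its complement in a copy of $\mathbb{CP}^2$ whose lines have a large integral area $\Lambda$. This defines $X$ and proves (1).

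For (2), take a page $\{s,t\text{ constant}\}$ and extend it to the torus over a point $(x,y)$ near the corner. It has area $y$. Since $(0,-1)=n\,(1,0)-\e\cdot\e(n,1)$, we can close it up with $n$ disks transverse to the first edge and $-\e$ disks transverse to the second. These disks have areas $x+1$ and $\e(nx+y)$. The resulting cycle meets the cocore of the handle algebraically once, so it is a generator $C$. Its area is
\[
y+n(x+1)-(nx+y)=n .
\]
With respect to the toric trivialization, the page contributes $\chi(\Sigma)=1-2g$ to $c_1(X)\cdot C$, and the disks contribute $n-\e$. The formulas in (2) follow.
\end{proof}

For the rest of the section assume that $\xi_\e$ is Milnor fillable. The coorientation does not matter, since we may pass to the complex conjugate singularity. A genus one L-space knot is a trefoil \cite{Gh}, so we also assume $g\ge2$.

Embed the singularity in $\mathbb C^N$. Let $D$ be the exceptional divisor of its minimal resolution, and let $h$ be the pullback of $|z|^2$. For small $\delta$, the function $h$ is strictly plurisubharmonic and has no critical points on $P\setminus D$, where $P=\{h\le\delta\}$. The manifold $P$ has a K\"ahler form that equals $-d(dh\circ J)$ near $\partial P$. Scale this form down and join $P$ to $X$ by a piece of the symplectization of $\xi_\e$. We obtain a closed symplectic manifold $(Z,\omega)$ with $b_1=0$ and $b^+=1$. Denote its canonical class by $\kappa$, and put $b=b_2(P)$.

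Extend $h$ over the connecting piece so that it increases along the Liouville flow and, near $\partial X$, depends only on the Liouville coordinate. Choose compatible almost complex structures $J_\nu$, $\nu=1,2,\dots$, as follows. On $P$ they are the complex structure. On $X$ they are independent of $\nu$. On the connecting piece they satisfy $dh\circ J_\nu=-f_\nu\lambda$ with $f_\nu>0$, where $\lambda$ is the Liouville form. Near $\partial X$ they are cylindrical, with a neck whose length tends to infinity. Such structures exist because the pointwise choices form a contractible space. For all of them the maximum principle holds: the restriction of $h$ to a holomorphic curve has no local maximum off $D$.

Define the \emph{degree} of $A\in H_2(Z)$ to be the integer
\[
\deg A=A\cdot(-\e C+\Lambda L).
\]
The components of $D$ have degree $0$, and $\deg C=n$. Moreover
\begin{equation}\label{eq:kappa}
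\deg\kappa\le-2,
\end{equation}
since $\deg\kappa$ equals $2g-2-n$ if $\e=-1$ and $n-2g-3\Lambda$ if $\e=1$.

An irreducible $J_\nu$--curve $A\not\subset D$ must enter the interior of $X$, by the maximum principle. Orient $A\cap\partial X$ as the boundary of the part of $A$ outside $X$. Proposition~\ref{prop:cap}(2) and Stokes' theorem give
\begin{equation}\label{eq:deg}
\deg A=\int_{A\cap X}\omega+\int_{A\cap\partial X}\lambda .
\end{equation}
The first term is positive and the second is nonnegative. So such a curve has degree at least $1$, and every effective class has nonnegative degree.

\begin{prop}\label{prop:sphere}
For each $\nu$ there is an embedded $J_\nu$--holomorphic sphere $A$ with $\deg A=1$, $A\cdot L=0$ and $A\cdot D=1$. Its area is bounded independently of $\nu$.
\end{prop}

\begin{proof}
We first find a class $A_0$ with $\deg A_0=1$, $A_0\cdot L=0$ and $A_0\cdot A_0-\kappa\cdot A_0\ge0$.

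Suppose that $\e=-1$. Take the Spin$^c$ structure on $X$ with $c_1\cdot C=n+4-2g$. It restricts to the structure labeled $g-2$ on $Y$. Extend it over $P$ as in Fact~(ii), and write the resulting Chern class as $-\kappa+2A_0$. Then $A_0\cdot C=1$. By \eqref{eq:d},
\[
(2A_0-\kappa)^2=\frac{(n+4-2g)^2}{n}-4d(Y,g-2)-b=1-b+8V_{g-2}\ge9-b=\kappa^2 ,
\]
which is the required inequality.

Suppose that $\e=1$. By McDuff's theorem \cite{McDuff}, the orthogonal complement of $L$ has a basis of pairwise orthogonal exceptional classes $E_i$. They are effective by Fact~(i) and \eqref{eq:kappa}, so $\deg E_i\ge0$. Since $P$ is sharp, Greene's theorem \cite{Greene} says that the coordinates of $C$ in this basis form a changemaker vector, up to signs. In particular one coordinate is $\pm1$. Take $A_0$ to be the corresponding $E_i$.

In both cases $\kappa-A_0$ has negative degree, so $A_0$ is effective by Fact~(i). A curve representing $A_0$ has exactly one component $A$ outside $D$, and this component has multiplicity one and degree one. Also $A\cdot L=0$ and $\omega(A)\le\omega(A_0)$. If $A\cdot D$ were zero, then $A$ would be an integral multiple of $C$, which is impossible because $\deg C=n>1$. So $A\cdot D\ge1$.

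We finish with the adjoint class argument familiar from the theory of open algebraic surfaces. Let $B=A+D$, and let $p_a(A)=1+\frac12(\kappa+A)\cdot A\ge0$. As $D$ is a tree of spheres,
\[
(\kappa+B)\cdot(\kappa+B)-\kappa\cdot(\kappa+B)=2\big(p_a(A)+A\cdot D-2\big).
\]
By \eqref{eq:kappa}, both $\kappa+B$ and $-B$ have negative degree, so neither is effective. Fact~(i) then gives $p_a(A)+A\cdot D\le1$. Hence $A\cdot D=1$ and $p_a(A)=0$. By the adjunction formula, $A$ is an embedded sphere.
\end{proof}

\begin{prop}\label{prop:annulus}
For large $\nu$, the sphere $A$ meets some level set $\{h=h_1\}$ in the neck transversely in a single circle, and this circle is isotopic to $K^*$.
\end{prop}

\begin{proof}
The sphere crosses every level of the neck, because it meets both $D$ and $X$. By \eqref{eq:deg}, the integral of the contact form over its intersection with $\partial X$ is less than $1$. The same holds at every lower level of the neck, since the exterior derivative of the contact form is nonnegative on holomorphic curves there.

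The spheres have bounded area. By Proposition~\ref{prop:cap}(3), all Reeb orbits of action at most $1$ are nondegenerate. So the compactness theorem of \cite{BEHWZ} applies, and any subsequence has a further subsequence converging to a holomorphic building. The top level of the building has at least one negative end, and the total action of its ends is at most $1$. By Proposition~\ref{prop:cap}(3) it has exactly one end, which covers $K^*$ once. Thus for large $\nu$ there is a level of the neck near which $A$ is $C^1$--close to the cylinder over $K^*$.
\end{proof}

Fix such a $\nu$. The sphere $A$ meets $D$ transversely at one smooth point. For small $h_0>0$, the set $A\cap\{h\le h_0\}$ is therefore a disk, and its boundary $\gamma$ is a meridian of one component of $D$. The exterior $M_0$ of $\gamma$ in $\{h=h_0\}$ is a graph manifold.

\begin{prop}\label{prop:rigid}
The manifolds $M$ and $M_0$ are homeomorphic.
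\end{prop}

\begin{proof}
By Proposition~\ref{prop:annulus}, $A\cap\{h\le h_1\}$ is a disk. Hence $A\cap\{h_0\le h\le h_1\}$ is an annulus in $Y\times[h_0,h_1]$, running from $\gamma$ up to $K^*$. At each critical point of $h|_A$ the Laplacian of $h|_A$ is positive. So a small perturbation of $h$ is Morse on the annulus and has no local maxima.

Let $N$ be the exterior of the annulus. It is a homology cobordism from $M_0$ to $M$, built from $M_0\times I$ by attaching equal numbers of $1$--handles and $2$--handles. In particular $\pi_1(M)\to\pi_1(N)$ is onto.

Next we show that $M_0$ is fibered with the same fiber as $M$. The class $C-nA$ is orthogonal to $C$ and $L$, so $C=nA+\sum m_vv$, where $v$ runs over the components of $D$. This divisor meets each $v$ with intersection number zero, and therefore the $m_v$ are positive. As the singularity is rational, near $D$ it is the divisor of a holomorphic function $F$. The argument of $F$ fibers $M_0$. It winds $n$ times around a meridian of $\gamma$, and this meridian is $\pm n$ times a generator of $H_1(M_0)\cong\Z$. So the fiber is connected.

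With $B=A+D$, A'Campo's formula (see \cite{EN}) gives the Euler characteristic of the fiber as
\[
-\sum_v m_v\,(\kappa+B)\cdot v=-(\kappa+B)\cdot(C-nA)=1-2g .
\]
Here we used $(\kappa+B)\cdot C=2g-1-n$ and $(\kappa+B)\cdot A=-1$. Thus the infinite cyclic covers $\widetilde M_0$ and $\widetilde M$ both have free fundamental group of rank $2g$.

We now follow the proof of \cite[Lemma~3.4]{GoRib}, using rational coefficients. The chain complex of $(\widetilde N,\widetilde M_0)$ is given by a square matrix of Laurent polynomials which is invertible at $1$. It is therefore injective. Consequently $H_2(\widetilde N)=0$, and $H_1(\widetilde M_0)\to H_1(\widetilde N)$ is injective. The map $H_1(\widetilde M)\to H_1(\widetilde N)$ is onto, so comparing dimensions shows that both maps are isomorphisms. Free groups are residually torsion-free nilpotent, so Stallings' theorem \cite{St} implies that $\pi_1(\widetilde M_0)$ and $\pi_1(\widetilde M)$ inject into $\pi_1(\widetilde N)$.

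It follows that $\pi_1(M)\cong\pi_1(N)$ and that $\pi_1(M_0)$ injects into this group. The side of $N$ identifies the two peripheral subgroups. So there is a $\pi_1$--injective map $M_0\to M$ that restricts to a homeomorphism of the boundaries. It has degree $\pm1$, and by Waldhausen's theorem \cite{Wa} it is homotopic to a homeomorphism.
\end{proof}

By Proposition~\ref{prop:rigid}, $M$ is a graph manifold. Hence $K$ is obtained from the unknot by cablings and connected sums \cite{GoSat}. L-space knots are prime \cite{Kr}, and the companion of a cabled L-space knot is an L-space knot \cite{Hom}. So no connected sum occurs, and Theorem~\ref{thm:main} is proved.

\section{Proofs of Theorems \ref{thm:seifert} and \ref{thm:T2}}\label{sect:apps}

We need two facts about tight contact structures.

\medskip
\noindent{\bf Fact (iii)} If $S^3_n(K)$ is an L-space and $n\ge2g(K)$, then $\xi_+$ and $\xi_-$ are tight. Indeed, $\widehat{HFK}(Y,K^*)$ and $\widehat{HF}(Y)$ have the same rank \cite{HeBerge}. So for either orientation the bottom level of the knot filtration injects into $\widehat{HF}$. Its image is generated by the contact invariant \cite{HP}.

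\smallskip
\noindent{\bf Fact (iv)} Let $P$ be a plumbing as in Theorem~\ref{thm:seifert}, with $\partial P$ an L-space. Up to isotopy, the tight contact structures on $\partial P$ are the Legendrian surgeries $\xi_\rho$ on the plumbing link. They are indexed by the characteristic vectors $\rho$ with $|\rho\cdot v|\le-2-v\cdot v$ for every vertex $v$, and $\rho$ is the first Chern class of the corresponding Stein structure on $P$. See \cite{Giroux,Honda} for lens spaces and \cite{Wu,GhSF} for three singular fibers; compare \cite{CM}.

\begin{proof}[Proof of Theorem \ref{thm:seifert}]
Let $\partial P=\e Y$. By Facts (iii) and (iv), $\xi_\e=\xi_\rho$ for some $\rho$. Glue the Stein structure on $P$ to the cap $X$ of Proposition~\ref{prop:cap}. The identity $c_1^2=2\chi+3\sigma$ for the closed manifold reads
\begin{equation}\label{eq:c1}
\frac{(n+2-2g)^2}{n}=9-b-\rho^2\quad(\e=-1),\qquad
\frac{(n-2g)^2}{n}=1+b+\rho^2\quad(\e=1).
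\end{equation}
All entries of the inverse of the intersection matrix of $P$ are negative, and $|\rho\cdot v|\le k\cdot v$. Hence $\rho^2\ge k^2$, with equality only for $\rho=\pm k$. This gives the two inequalities.

The Milnor fillable structure on $\partial P$ is tight, so it is $\xi_{\rho'}$ for some $\rho'$. It is also filled by the resolution, whose first Chern class is $-k$. Computing its $d_3$--invariant from the two fillings gives $\rho'^2=k^2$, so $\rho'=\pm k$. The structures $\xi_k$ and $\xi_{-k}$ are conjugate, so both are Milnor fillable. In the case of equality, Theorem~\ref{thm:main} therefore applies.

It remains to consider torus knots. Let $\Gamma\subset\mathbb C^2$ be the curve $z_1^u=z_2^w$.

If $n>uw$, take the minimal embedded resolution of $\Gamma$ and blow up $n-uw$ more times where the strict transform meets the exceptional divisor. All exceptional curves except the last form the plumbing $P$ bounded by $S^3_n(T_{u,w})$. Its orthogonal complement is generated by $\sum m_iE_i$, where the $m_i$ are the multiplicities of the strict transforms at the points blown up. They satisfy $\sum m_i^2=n$ and $\sum m_i=n-2g$.

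If $n<uw$, compactify $\mathbb C^2$ to the weighted projective plane $\mathbb P(w,u,1)$ and resolve its two singular points. Then blow up $uw-n$ times at the point at infinity of $\Gamma$. All curves at infinity except the last form the plumbing $P$ bounded by $-S^3_n(T_{u,w})$. The closure of $\Gamma$ is disjoint from $P$, has square $n$, and has arithmetic genus $g$.

In both cases, computing the square of the canonical class gives \eqref{eq:c1} with $\rho=-k$.
\end{proof}

The next proposition determines the Alexander polynomial in the setting of Theorem~\ref{thm:T2}.

\begin{prop}\label{prop:alex}
Let $T=T_{2g+1,2}$, where $g\ge2$. Suppose that $2g\le n\le4g-1$ and $(g,n)\ne(4,15)$. If $S^3_n(K)\cong S^3_n(T)$, then $K$ is an L-space knot and $\Delta_K=\Delta_T$.
\end{prop}

\begin{proof}
The surgery is an L-space, so $K$ is an L-space knot. Write $d_K$ and $d_T$ for the two functions \eqref{eq:d} on $\Z/n\Z$. The homeomorphism preserves conjugation and the linking form. Hence
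\[
d_K(i)=d_T(ai+a'),\qquad a^2\equiv1,\quad 2a'\equiv0\pmod n .
\]
Since $d_T$ is even, we may assume $1\le a\le n/2$.

By \eqref{eq:d}, consecutive values of $d_K$ differ by less than $2$. Let $[j]\in\{0,1\}$ be the parity of $j$. Since $V_j(T)=\lceil(g-j)/2\rceil$ for $0\le j\le g$, we have
\[
d_T(j)=\frac{n-1}4-g+\frac{j^2}n-[g-j]\qquad(|j|\le g).
\]
The numbers $d_T(g)$ and $d_T(g-a)$ are consecutive values of $d_K$. Therefore
\begin{equation}\label{eq:a}
a(2g-a)<(2-[a])\,n .
\end{equation}

Suppose that $a>1$. Then $n\ge8$. Put $m=n-2a>0$, so that
\[
m^2\equiv4\pmod n,\qquad m\le2(2g-a)-1 .
\]

Let $a$ be odd. If $2g-a=1$, then $m=1$ and $n$ divides $3$, which is impossible. So $a\ge3$ and $2g-a\ge3$. Now \eqref{eq:a} gives $3(2g-3)<4g-1$, whence $g=a=3$ and $n=8$. This violates \eqref{eq:a}.

Let $a$ be even, so that $n$ is odd. There are three possibilities. If $a\le4$, then $n$ divides $15$. If $2g-a\le4$, then $m\le7$, so $n$ divides $21$ or $45$. Otherwise \eqref{eq:a} gives $6(2g-6)<8g-2$, so $n\le31$. In each case the only solutions of $a^2\equiv1$ with $a$ even and $a\le n/2$ are $(n,a)=(15,4)$ and $(21,8)$. By \eqref{eq:a} and our hypotheses, $(g,n)$ is $(5,15)$ or $(6,21)$, and $a'=0$. In the first case \eqref{eq:d} yields $V_6(K)=0$ and $V_7(K)=1$. In the second it yields $V_7(K)=0$ and $V_8(K)=1$. Both contradict the monotonicity of $V_j(K)$.

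Thus $a=1$. If $a'=n/2$, then $d_K(1)-d_K(0)$ would be congruent modulo $2$ to both $\frac1n-1$ and $\frac1n$. So $a'=0$, and $V_j(K)=V_j(T)$ for $0\le j\le n/2$. As $g\le n/2$ and $V_g(T)=0$, all the torsion coefficients agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:T2}]
The case $g=1$ is in \cite{OS}. For $n\ge4g$, the slope is known to be characterizing unless $(g,n)=(5,21)$; see Corollary~1.3, Theorem~1.6 and the discussion between them in \cite{NiEx}.

In the remaining range, suppose that $(g,n)\neq(4,15)$ and $S^3_n(K)\cong S^3_n(T_{2g+1,2})$. By Proposition~\ref{prop:alex}, $K$ has the Alexander polynomial of $T_{2g+1,2}$, and in particular it has genus $g$. So $K$ attains equality in Theorem~\ref{thm:seifert}, and it is an iterated torus knot.

Normalize Alexander polynomials to begin $1-t+\cdots$. If an L-space knot is the $(u,w)$--cable of a nontrivial knot $K'$, then $u>w\ge2$ by \cite{Hom}, and the coefficient of $t^2$ in $\Delta_{K'}(t^w)\Delta_{T_{u,w}}(t)$ vanishes. This coefficient also vanishes for $T_{u,w}$ when $u,w\ge3$. For $K$ it equals $1$. Hence $K=T_{2g+1,2}$.

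Finally we check the two exceptions. The first is $S^3_{21}(T_{11,2})\cong S^3_{21}(T_{5,4})$ \cite{NZ1}. For the second, recall that for $0<r<uw$,
\[
-S^3_r(T_{u,w})=M\Big(-1;\frac{u'}u,\frac{w'}w,\frac{-1}{uw-r}\Big),\qquad\text{where }\ \frac{u'}u+\frac{w'}w=1+\frac1{uw}.
\]
So $-S^3_{15}(T_{9,2})$ and $-S^3_{15/4}(T_{3,2})$ are both $M(-2;\frac12,\frac23,\frac59)$. By \cite{GoSat}, $S^3_{15/4}(T_{3,2})$ is the $15$--surgery on the $(7,2)$--cable of $T_{3,2}$.
\end{proof}

\end{document}
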